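\documentclass[reqno]{amsart}

\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\II}{II}

\newcommand{\R}{\mathbb R}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\title[Lipschitz--Killing curvatures]{Lipschitz--Killing curvatures\\under an upper curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Lipschitz--Killing curvature of a Riemannian manifold, including the Chern--Gauss--Bonnet integrand, satisfies an $L^1$ estimate that depends only on the dimension and on one-sided bounds: from above for sectional curvature and volume, and from below for injectivity radius.
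We also prove that the corresponding measures converge under Gromov--Hausdorff convergence, whatever the singularities of the limit.
Consequently all intrinsic volumes extend continuously to the limit spaces.
This establishes, for upper curvature bounds, the analogues of Alesker's boundedness and continuity conjectures.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Main results}\label{sec:main}

Throughout, Riemannian manifolds are connected and complete, the dimension $n$ is at least $2$, and $0<r\le1$.
For $0\le j\le n/2$, let $L_j$ be the $j$-th Lipschitz--Killing curvature, a polynomial of degree $j$ in the curvature tensor (see Section \ref{sec:df}).
Thus $L_0=1$, $L_1$ is half the scalar curvature, and $L_{n/2}$ is the Chern--Gauss--Bonnet integrand.
The \textit{curvature measures} of $M$ are
\[\Phi_{n-2j}(M)=(2\pi)^{-j}L_j\vol.\]
For closed $M$, their total masses are the \textit{intrinsic volumes} $V_{n-2j}(M)$, the coefficients in Weyl's tube formula.
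Our main results are the following.

\begin{thm}\label{thm:bdd}
Suppose an $n$-dimensional Riemannian manifold $M$ has sectional curvature $\le1$, injectivity radius $\ge r$, and volume $\le V$.
Then for every $0\le j\le n/2$,
\[\int_M|L_j|\le C(n,r,V).\]
Moreover, $\int_{B(x,s)}|L_j|\le C(n,r,V)s^{n-2j}$ for all $x\in M$ and $s\le r/2$.
\end{thm}

\begin{thm}\label{thm:conv}
Let $M_i$ be $n$-dimensional Riemannian manifolds with sectional curvature $\le1$ and injectivity radius $\ge r$, converging to a proper metric space $X$ in the pointed Gromov--Hausdorff topology.
Then for every $j$, the measures $\Phi_{n-2j}(M_i)$ converge weakly to a signed Radon measure $\Phi_{n-2j}(X)$.

The restriction of $\Phi_{n-2j}(X)$ to an open subset depends only on the metric of that subset.
If the subset is a smooth Riemannian manifold, it is the usual curvature measure.
\end{thm}

In particular, all intrinsic volumes extend continuously to the Gromov--Hausdorff closure of the class in Theorem \ref{thm:bdd}.
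This closure consists of GCBA spaces in the sense of Lytchak--Nagano \cite{LN:geo}, and we make no assumption on their singularities.

The starting point of this paper is the theorem of Fujioka \cite[1.1, 1.3]{F}, which is the global estimate of Theorem \ref{thm:bdd} for $j=1$.
It is the counterpart of Petrunin's estimate under a lower curvature bound \cite{Pet:int} (see \cite{Li} for a recent extension of the latter).
Following the convergence theorem of Lebedeva--Petrunin \cite{LP}, Fujioka conjectured that the curvature tensors converge weakly under an upper curvature bound \cite[1.5]{F}.
This corresponds to $j=1$ in Theorem \ref{thm:conv}; see Remark \ref{rem:tensor}.
Convergence of volume ($j=0$) is due to Nagano \cite{N}, and that of the Euler characteristic $V_0$ follows from topological stability \cite{Peter}, \cite{LN:top}.

The point of our theorems is the range $j\ge2$, where the integrand is nonlinear in the curvature tensor $R$.
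The assumptions give no $L^p$ bound on $R$ for any $p>1$, as one sees by smoothing a cone point of angle $>2\pi$ on a surface and multiplying by a flat torus.
So the individual monomials of $L_j$ cannot be estimated by powers of $|R|$.
Furthermore, for $j\ge3$ a sign of the sectional curvature does not in general give a sign of $L_j$ \cite{Ger}.

The $L^1$ norm of the Chern--Gauss--Bonnet integrand is scale invariant, and the proof of Theorem \ref{thm:bdd} also yields

\begin{cor}\label{cor:had}
Let $M$ be an $n$-dimensional Cartan--Hadamard manifold such that $\vol B(p,s)\le\theta s^n$ for some $p\in M$ and all $s>0$.
Let $\kappa(x)$ be the minimum of the absolute values of the sectional curvatures at $x$.
Then
\[\int_M\kappa^{n/2}\le C(n,\theta),\quad\text{and}\quad\int_M|L_{n/2}|\le C(n,\theta)\ \text{ if $n$ is even}.\]
\end{cor}

Alesker, in a project with Petrunin, conjectured that intrinsic volumes are bounded under a \textit{lower} curvature bound and a diameter bound, and that they converge in the absence of collapse \cite[\S3]{A}.
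The cases covered by the results listed there and by \cite{LP} are $V_n$, $V_{n-2}$, and $V_0$.
Theorems \ref{thm:bdd} and \ref{thm:conv} give both statements for upper curvature bounds, in the stronger form of measures.
In the original setting, the same proof gives a partial answer.

\begin{thm}\label{thm:cbb}
Let $M_i$ be closed $n$-dimensional Riemannian manifolds with sectional curvature $\ge-1$, converging to a compact $n$-dimensional Alexandrov space $X$.
Assume that every space of directions of $X$ has radius $>\pi/2$.
Then for every $j$, the measures $\Phi_{n-2j}(M_i)$ have bounded total variation and converge weakly to a measure depending only on $X$.
\end{thm}

We do not prove Alesker's conjectures for sharper singularities or for collapsing sequences; see Remark \ref{rem:cbb}.

\subsection{Analogies and differences}\label{sec:ad}

The proofs in \cite{Pet:int} and \cite{F} descend through level sets to the two-dimensional Gauss--Bonnet theorem.
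We share with them the use of convexity of distance functions, but we need neither strainers nor a rescaling theorem.
The only geometric input besides the curvature bound is a finite collection of strictly convex functions $f_\alpha$ whose differentials positively span each cotangent space.
We call it a convex frame.
Its construction combines the distance embeddings of \cite{LN:geo} with a convexification trick going back to Perelman (cf.\ \cite{Per}).

The proof of Theorem \ref{thm:bdd} has two steps.
\begin{enumerate}
\item We parametrize the manifold by the minimum points of $\psi+\sum a_\alpha f_\alpha$, where $\psi$ is any convex function.
In the variables $a$, the trace of $R$ with respect to the Hessian is a sum of derivatives of bounded quantities (Lemma \ref{lem:id}).
This identity takes the place of the Bochner formula, and gives an estimate that is linear in $R$ and uniform in $\psi$.
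\item We choose $\psi$ by optimal transport, depending on $R$.
This turns the linear estimate into one of degree $n/2$.
\end{enumerate}
Step (2) adapts Serre's proof of compensated integrability for divergence-free positive tensors \cite{S}.

For Theorem \ref{thm:conv}, we regard $L_j$ as a member of a family of Gaussian expressions of Mathai--Quillen type \cite{MQ}, depending on a function and on a variance $t$.
The relation of such expressions to critical points of random functions is well known; see \cite{AT}.
At $t=0$ they count critical points, and converge for topological reasons.
Here we use the stability of persistent homology, an idea introduced for curvatures of subsets of Euclidean space by Cohen-Steiner--Edelsbrunner \cite{CE} and developed by Cohen-Steiner--Commaret \cite{CC1}, \cite{CC2}.
Those results do not apply directly, since we have no convergent \textit{isometric} embeddings.
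To pass from $t=0$ to $t=1$, we show that the difference of two partial limits solves a degenerate heat equation whose coefficients are determined by $X$.

\step{Organization}
Section \ref{sec:pre} introduces double forms, convex frames, and the Gaussian expressions.
Section \ref{sec:bdd} proves the main estimate and deduces Theorem \ref{thm:bdd} and Corollary \ref{cor:had}.
Section \ref{sec:conv} proves Theorem \ref{thm:conv}.
Both sections are written for either sign of the curvature bound, so Theorem \ref{thm:cbb} only requires a construction of frames, which is given in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}\label{sec:not}

We write $|xy|$ for distance, $B(x,s)$ and $\bar B(x,s)$ for open and closed balls, $g$ for the metric tensor, and $K$ for sectional curvature.
The vector $\log_xy$ is the initial velocity of a minimizing geodesic from $x$ to $y$ parametrized on $[0,1]$.
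Integrals over manifolds use the Riemannian volume, and determinants of bilinear forms are taken with respect to $g$.
Repeated Greek indices are summed.
The letters $C$ and $c$ stand for positive constants that may change from line to line.
A Gromov--Hausdorff convergence is always realized in a common proper metric space, which gives a meaning to the convergence of points, functions, and measures.

We will smooth a semiconvex Lipschitz function $\psi$ by the convolution of Greene--Wu \cite{GW}: $\psi_\varepsilon(x)$ is the average of $\psi\circ\exp_x$ against a radial mollifier of width $\varepsilon$.
On compact sets this preserves Lipschitz constants and lower Hessian bounds, up to errors tending to $0$ with $\varepsilon$.
Moreover, $\Hess\psi_\varepsilon\to\Hess\psi$ at every point where $\psi$ has a second-order Taylor expansion.
Indeed, the remainder is $o(\varepsilon^2)$ on the support of the kernel, whose second derivatives are $O(\varepsilon^{-n-2})$.

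\subsection{Double forms}\label{sec:df}

Double forms are the elements of $\bigwedge T_x^*\otimes\bigwedge T_x^*$, with the product $(\omega\otimes\eta)(\omega'\otimes\eta')=(\omega\wedge\omega')\otimes(\eta\wedge\eta')$.
Those of bidegrees $(k,k)$ form a commutative algebra, which contains the bilinear forms ($k=1$) and the curvature tensor ($k=2$).
We normalize $R$ so that $R=g^2/2$ on the unit sphere.
Let $[\Omega]$ be the coefficient of $\vol\otimes\vol$ in $\Omega$.
Then
\[L_j=\frac{[R^jg^{n-2j}]}{j!\,(n-2j)!}.\]
For tuples of functions $p=(p_1,\dots,p_k)$ and $q=(q_1,\dots,q_k)$, put
\[(p|q)=(dp_1\wedge\dots\wedge dp_k)\otimes(dq_1\wedge\dots\wedge dq_k).\]
The tuple $p$ with its $l$-th entry deleted is denoted by $p^l$.
For an invertible symmetric bilinear form $S$, diagonalization shows
\begin{equation}\label{eq:minor}
[(p|q)e^S]=\det S\cdot\det\bigl(S^{-1}(dp_l,dq_m)\bigr)_{l,m}.
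\end{equation}

Let $P$ be a positive definite symmetric bilinear form.
The norm of a covariant tensor with respect to the inner product $P$ is denoted by $|\cdot|_P$; it decreases as $P$ increases.
Computing in a $P$-orthonormal basis, we get
\begin{equation}\label{eq:mixed}
|[R^jS_1\cdots S_{n-2j}]|\le C(n)|R|_P^j\,|S_1|_P\cdots|S_{n-2j}|_P\det P
\end{equation}
for all bilinear forms $S_l$.
For such a basis $\{e_l\}$, put
\[\Sc_P=\sum_{l,m}R(e_l\wedge e_m,e_l\wedge e_m).\]
If $P\ge g$, then
\begin{equation}\label{eq:sign}
|R|_P\le
\begin{cases}
C(n)(n^2-\Sc_P)&\text{if }K\le1,\\
C(n)(n^2+\Sc_P)&\text{if }K\ge-1.
\end{cases}
\end{equation}
Indeed, the algebraic curvature tensor $g^2/2\mp R$ is nonnegative on decomposable $2$-vectors.
This property does not depend on the inner product, so its $P$-norm is bounded by a dimensional multiple of its $P$-trace.

\subsection{Convex frames}\label{sec:frame}

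\begin{dfn}\label{dfn:frame}
A \textit{convex frame} of size $\Lambda$ on $\bar B(o,\rho)$, where $\rho\le1$, is a smooth map $F=(f_1,\dots,f_N)$ defined on a neighborhood of this ball, such that $N\le\Lambda$, $F(o)=0$, and
\[|df_\alpha|\le\Lambda,\qquad\Hess f_\alpha\ge g,\qquad\max_\alpha df_\alpha(v)\ge|v|\]
for all $\alpha$ and all tangent vectors $v$.
\end{dfn}

The last condition implies that $\sum df_\alpha\otimes df_\alpha\ge g$ and that the convex hull of the $df_\alpha$ contains the unit ball of each cotangent space.
By convexity,
\begin{equation}\label{eq:bilip}
|xy|\le\max_\alpha\bigl(f_\alpha(y)-f_\alpha(x)\bigr)
\end{equation}
if a minimizing geodesic from $x$ to $y$ lies in $\bar B(o,\rho)$.
This holds if $x=o$, or if $x,y\in\bar B(o,\rho/2)$.
In particular, $\bar B(o,\rho/2)$ can be covered by $C(\Lambda,\varepsilon)$ balls of radius $\varepsilon$ centered in it.

A frame also gives uniform local contractibility.
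For $x\in\bar B(o,\rho/2)$, some convex combination $u$ of the $f_\alpha$ is critical at $x$, so $|xy|^2/2\le u(y)-u(x)\le\Lambda|xy|$ on $B(x,\rho/2)$.
Hence the downward gradient flow of $u$ contracts $B(x,\varepsilon)$ inside $B(x,\sqrt{2\Lambda\varepsilon})$, whenever the latter radius is less than $\rho/2$.

We associate two objects with a frame.
The first is the pseudo-inverse $G=(G_{\alpha\beta})$ of the matrix $(\langle df_\alpha,df_\beta\rangle)$.
The latter has constant rank $n$, so $G$ is smooth, and
\begin{equation}\label{eq:G}
g=G_{\alpha\beta}\,df_\alpha\otimes df_\beta,\qquad0\le G\le I.
\end{equation}
The second is a barrier.
Fix a smooth convex function $\vartheta$ on $\R$ with $\vartheta(s)=0$ for $s\le\rho/8$ and $\vartheta(s)=s-\rho/4$ for $s\ge3\rho/8$, and put
\[b=\sum_\alpha\vartheta(f_\alpha),\qquad E=\bar B(o,\rho/8\Lambda).\]
Then $b$ is convex, vanishes with all its derivatives on $E$, and satisfies $b(x)\ge|ox|-\rho/4$.

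\begin{lem}\label{lem:frame}
Suppose $K\le1$, the injectivity radius is at least $r$, and $\vol B(o,r)\le V$.
Then there is a convex frame of size $\Lambda$ on $\bar B(o,\rho)$, where $\Lambda$ and $\rho<r/20$ depend only on $n$, $r$, and $V$.

In the situation of Theorem \ref{thm:conv}, let $o_i\to o\in X$.
Then for some $\rho<r/20$ and all large $i$ there are convex frames of a fixed size on $\bar B(o_i,\rho)$ that converge uniformly.
\end{lem}

\begin{proof}
Take a finite set $\mathcal P\subset B(o,r/2)\setminus B(o,r/8)$ whose $r/100$-neighborhood contains all $q$ with $r/5\le|oq|\le r/3$.
By G\"unther's volume comparison, we may assume $\#\mathcal P\le C(n,r,V)$.
For $p\in\mathcal P$, the function $w_p=|p\cdot|-|po|$ is smooth and convex on $B(o,r/20)$.
Given a unit vector $v$ at a point $x$ of this ball, take $p\in\mathcal P$ within $r/100$ of $\exp_x(-rv/4)$.
Rauch comparison gives $|\log_xp+rv/4|\le r/50$, so $dw_p(v)\ge1/2$.
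Thus on a ball of definite radius we have
\begin{equation}\label{eq:pre}
w_p(o)=0,\quad|dw_p|\le2,\quad\Hess w_p\ge-Cg,\quad\max_pdw_p(v)\ge c|v|.
\end{equation}

Any finite collection satisfying \eqref{eq:pre} produces a frame.
Put $\delta=c/(8\,\#\mathcal P)$ and
\[f_p=\frac2c\Bigl(w_p+\sum_{q\in\mathcal P}(\delta w_q+\lambda w_q^2)\Bigr).\]
On a ball where all $2\lambda|w_q|\le\delta$, the differential of the sum over $q$ has norm at most $c/2$, and its Hessian is at least $(2\lambda c^2-2\delta C\,\#\mathcal P)g$.
It suffices to choose first $\lambda$ large and then $\rho$ small.

For the second statement, take $\mathcal P$ to be a lift of a sufficiently fine finite net in the corresponding annulus of $X$.
\end{proof}

\subsection{Gaussian forms}\label{sec:gauss}

Let $\gamma_t(v)=(2\pi t)^{-n/2}e^{-|v|^2/2t}$.
For a smooth function $u$, a double form $\Omega$ of bidegree $(k,k)$, and $t>0$, define
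\[\tau_t(\Omega;u)=\gamma_t(\nabla u)\,[\Omega\,e^{\Hess u+tR}],\qquad T_t(\Omega;u)=\int_M\tau_t(\Omega;u),\]
the latter for compactly supported $\Omega$.
Note that
\begin{equation}\label{eq:LK}
\tau_1(g^{n-2j};0)=(2\pi)^{-n/2}(n-2j)!\,L_j.
\end{equation}

We will let $u=u_a=a_\alpha f_\alpha$ range over the combinations of a finite family of functions whose differentials span each cotangent space, and regard $\tau_t(\Omega)$ and $T_t(\Omega)$ as functions of $a$.
If $q$ belongs to the family, $\partial_q$ is the derivative with respect to its coefficient.
The family is enlarged when needed.
Since $a\mapsto\nabla u_a(x)$ is a linear surjection, we may also take $t=0$, with $\gamma_0$ the Dirac distribution.
Then $\tau_0(\Omega)$ and $T_0(\Omega)$ are measures in $a$.
Clearly $T_t(\varphi(p|q))=T_t(\varphi(q|p))$.

\begin{lem}\label{lem:gauss}
Let $\varphi$ be a smooth function with compact support and $t\ge0$.
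If $p$ has $k$ entries and $q$ has $k+1$ entries, then
\begin{equation}\label{eq:closed}
\sum_{m}(-1)^{m-1}\partial_{q_m}T_t\bigl(\varphi(p|q^m)\bigr)=-T_t\bigl((\varphi,p|q)\bigr).
\end{equation}
If $Z=(Z_l)$ is an isometric embedding of a neighborhood of the support of $\Omega$ into a Euclidean space, then for $t>0$,
\begin{equation}\label{eq:nash}
\partial_tT_t(\Omega)=\frac12\sum_l\partial_{Z_l}^2T_t(\Omega).
\end{equation}
\end{lem}

\begin{proof}
The pairs $(x,a)$ with $du_a(x)=0$ form a manifold, which is naturally oriented as the zero set of a transversal section of $T^*M$.
Let $\pi(x,a)=a$.
Where $S=\Hess u_a$ is invertible, $\pi$ is a local diffeomorphism whose sign is that of $\det S$.
There $\partial x/\partial a_\alpha=-S^{-1}df_\alpha$, and the measure $\gamma_0(\nabla u_a)\,da\,d\vol$ corresponds to $|\det S|^{-1}da$.
Hence by \eqref{eq:minor}, a compactly supported $k$-form $\omega$ on $M$ is pushed forward to the current
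\[\pi_*\omega=(-1)^k\sum_{\alpha_1<\dots<\alpha_k}T_0\bigl(\omega\otimes(df_{\alpha_1}\wedge\dots\wedge df_{\alpha_k})\bigr)\,da_{\alpha_1}\wedge\dots\wedge da_{\alpha_k}.\]
The underlying equality of integrands is an identity of linear algebra that is continuous in $S$, so it also holds where $S$ is degenerate.
Stokes' theorem gives $d\pi_*\omega=\pi_*d\omega$, which is \eqref{eq:closed} for $t=0$.

An embedding $Z$ exists by Nash's theorem.
Let $z$ be a centered Gaussian vector with covariance $tI$.
At a given point, the gradient of $\langle z,Z\rangle$ is the tangential part of $z$, and is independent of the Hessian $\langle z,\II\rangle$.
By the Gauss equation, $\mathbb E\,e^{\langle z,\II\rangle}=e^{tR}$.
Therefore
\[\tau_t(\Omega;u)=\mathbb E\,\tau_0(\Omega;u+\langle z,Z\rangle).\]
Thus $T_t$ is the convolution of $T_0$ with the heat kernel in the coefficients of the $Z_l$.
This gives \eqref{eq:nash}, and \eqref{eq:closed} for $t>0$.
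\end{proof}

We have no control over $Z$.
The following lemma lets us eliminate it by means of $\sum_l(Z_l|Z_l)=g$.

\begin{lem}\label{lem:swap}
Let $p$ and $q$ have $k$ entries each.
Let $\varphi$ and $\varphi'$ have compact supports, with $\varphi'=1$ near the support of $\varphi$.
Then for any smooth functions $v$ and $w$,
\begin{equation}\label{eq:swap}
\partial_v\partial_wT_t\bigl(\varphi(p|q)\bigr)=\sum_{l,m}(-1)^{l+m}\partial_{p_l}\partial_{q_m}T_t\bigl(\varphi(v|w)(p^l|q^m)\bigr)+\mathcal E.
\end{equation}
Here $\mathcal E$ is a finite sum of terms $\pm\partial_yT_t(\varphi'(v|w)(p'|q'))$, where $p'$ and $q'$ have $k$ entries each.
These entries and $y$ are among $\varphi,p_l,q_m$, and the list of signs and of $y,p',q'$ does not depend on $v$ and $w$.
\end{lem}

\begin{proof}
Formula \eqref{eq:closed} for the tuple $(w,q)$ reads
\[\partial_wT_t\bigl(\varphi(p|q)\bigr)=\sum_m(-1)^{m-1}\partial_{q_m}T_t\bigl(\varphi(p|w,q^m)\bigr)-T_t\bigl(\varphi'(\varphi,p|w,q)\bigr).\]
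Apply $\partial_v$, and use \eqref{eq:closed} with the two sides of the bar interchanged:
\begin{align*}
\partial_vT_t\bigl(\varphi(p|w,q^m)\bigr)&=\sum_l(-1)^{l-1}\partial_{p_l}T_t\bigl(\varphi(v,p^l|w,q^m)\bigr)\\
&\qquad-T_t\bigl(\varphi'(v,p|\varphi,w,q^m)\bigr),\\
\partial_vT_t\bigl(\varphi'(\varphi,p|w,q)\bigr)&=\partial_\varphi T_t\bigl(\varphi'(v,p|w,q)\bigr)\\
&\qquad+\sum_l(-1)^l\partial_{p_l}T_t\bigl(\varphi'(v,\varphi,p^l|w,q)\bigr).
\end{align*}
In the last equality we used $d\varphi\otimes d\varphi'=0$.
\end{proof}

\section{Boundedness}\label{sec:bdd}

In this section $M$ satisfies either $K\le1$ or $K\ge-1$, and $F$ is a convex frame of size $\Lambda$ on $\bar B(o,\rho)$.
All functions are defined on a neighborhood of this ball.
For a smooth function $h$ with $\Hess h\ge g$, put
\[D_h(x)=\inf\left\{(1+|R|_P)^{n/2}\det P\ \middle|\ P\ge\Hess_xh\right\}.\]
This function is upper semicontinuous and at least $1$.
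By \eqref{eq:mixed},
\begin{equation}\label{eq:dom}
|[R^jS_1\cdots S_{n-2j}]|\le C(n)D_h\prod_l|S_l|_{\Hess h}.
\end{equation}
In particular, $|L_j|\le C(n)D_h$.
The following is our main estimate; its second part is needed in Section \ref{sec:conv}.

\begin{thm}\label{thm:est}
Suppose $h$ is $\ell$-Lipschitz.
There is $C=C(n,\Lambda,\rho,\ell)$ with the following properties.
\begin{enumerate}
\item $\int_{\bar B(o,\rho/2)}D_h\le C$.
\item For any $\varepsilon>0$, there are a smooth $C$-Lipschitz function $\psi$ with $\Hess\psi\ge\Hess h$ and a Borel set $S\subset E$ such that
\[\int_SD_h<\varepsilon,\qquad D_h\le C\det\Hess\psi\ \text{ on }E\setminus S.\]
\end{enumerate}
\end{thm}

\step{Step 1}
We begin with an identity.
Let $\psi$ be smooth, and let $x(a)$ be a smooth family of critical points of $\psi+a_\alpha f_\alpha$ with positive definite Hessians $P=P_a$, where $a$ ranges over an open subset of $\R^N$.
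Write $\partial_\alpha=\partial/\partial a_\alpha$ and
\[H_\alpha=\Hess f_\alpha,\quad\eta_\alpha=\tr(P^{-1}H_\alpha),\quad\eta_{\alpha\beta}=\tr(P^{-1}H_\alpha P^{-1}H_\beta).\]
Tensors and functions on $M$ are evaluated at $x(a)$.

\begin{lem}\label{lem:id}
We have
\[-\Sc_P=\partial_\alpha\partial_\beta G_{\alpha\beta}-2\partial_\alpha(G_{\alpha\beta}\eta_\beta)+G_{\alpha\beta}(\eta_\alpha\eta_\beta-\eta_{\alpha\beta}).\]
\end{lem}

\begin{proof}
Append the components $Z_l$ of a local isometric embedding to the $f_\alpha$.
By the implicit function theorem, $x(a)$ extends to small values of the new coefficients.
In this proof Greek indices run over the enlarged family, and $l$ over the new indices.
We have $\partial_\alpha x=-Y_\alpha$, where $Y_\alpha=P^{-1}df_\alpha$.
For a smooth matrix field $A$ on $M$, put
\[\mathcal L(A)=\partial_\alpha\partial_\beta A_{\alpha\beta}-\partial_\alpha(A_{\alpha\beta}\eta_\beta)-\partial_\beta(A_{\alpha\beta}\eta_\alpha)+A_{\alpha\beta}(\eta_\alpha\eta_\beta-\eta_{\alpha\beta}).\]

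We claim that $\mathcal L(A)=0$ if $A_{\alpha\beta}\,df_\alpha\otimes df_\beta=0$.
Let $\Pi$ be the orthogonal projection onto $\{\nu\mid\nu_\alpha df_\alpha=0\}$.
Then $A=\Pi A+(I-\Pi)A\Pi$.
Since $\mathcal L$ is linear and invariant under transposition, we may assume $A_{\alpha\beta}=\nu_\alpha w_\beta$, where $\nu$ and $w$ are smooth and $\nu_\alpha df_\alpha=0$.
Differentiating this relation gives $d\nu_\alpha\otimes df_\alpha=-\nu_\alpha H_\alpha$, and hence
\[\partial_\alpha\nu_\alpha=-d\nu_\alpha(Y_\alpha)=\nu_\alpha\eta_\alpha.\]
When $a$ moves in the direction $\nu$, the point $x(a)$ does not move, and $P$ changes at the rate $\nu_\alpha H_\alpha$.
So $\nu_\alpha\partial_\alpha w_\beta=0$ and $\nu_\alpha\partial_\alpha\eta_\beta=-\nu_\alpha\eta_{\alpha\beta}$.
It follows that
\[\partial_\alpha A_{\alpha\beta}=A_{\alpha\beta}\eta_\alpha,\qquad\partial_\alpha(A_{\alpha\beta}\eta_\beta)=A_{\alpha\beta}(\eta_\alpha\eta_\beta-\eta_{\alpha\beta}),\]
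which proves the claim.

By \eqref{eq:G} and the claim, $\mathcal L(G\oplus0)=\mathcal L(0\oplus I)$.
It remains to compute the latter.
The Gauss equation gives $\sum_l(\eta_l^2-\eta_{ll})=\Sc_P$.
Since the second fundamental form is normal, $\sum_lH_l\otimes dZ_l=0$.
Thus $\sum_lH_l\otimes Y_l=0$, and differentiation followed by a $P$-trace gives $\sum_l\nabla_{Y_l}H_l=-\sum_l\eta_lH_l$.
The covariant derivative of $P$ along $\partial_l$ is $H_l-\nabla_{Y_l}\Hess(\psi+a_\alpha f_\alpha)$.
Its second term makes no contribution to $\sum_l\partial_l\eta_l$, because $\sum_lH_l\otimes Y_l=0$.
Therefore
\[\sum_l\partial_l\eta_l=-\sum_l\tr(P^{-1}\nabla_{Y_l}H_l)-\sum_l\eta_{ll}=\Sc_P,\]
and $\mathcal L(0\oplus I)=-2\Sc_P+\Sc_P$.
\end{proof}

\step{Step 2}
Next we prove the linear estimate.
Put $H=\sum_\alpha\Hess f_\alpha$.

\begin{prop}\label{prop:lin}
Let $\psi$ be smooth, convex, and $\ell$-Lipschitz, and put $P=\Hess\psi+H$.
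Then
\[\int_E(1+|R|_P)\det P\le C(n,\Lambda,\rho,\ell).\]
\end{prop}

\begin{proof}
Put $\ell'=3+\ell+3\Lambda^2$ and consider the cubes
\[Q_0=[2,\ell'+1]^N\subset Q=(1,\ell'+2)^N.\]
Choose $\lambda=\lambda(\Lambda,\rho,\ell)$ so large that, for all $a\in Q$, the function $\psi+\lambda b+a_\alpha f_\alpha$ is greater on $\partial B(o,\rho/2)$ than at $o$.
Being strictly convex, it has exactly one critical point $x(a)$ in $B(o,\rho/2)$.
Its Hessian $P_a$ there satisfies $P_a\ge H\ge g$, and
\begin{equation}\label{eq:comp}
P\le P_a\le(\ell'+2)P\quad\text{if }x(a)\in E.
\end{equation}
The map $x\colon Q\to M$ is a smooth $C$-Lipschitz submersion, since $\partial_\alpha x=-P_a^{-1}df_\alpha$.

As $0\le H_\alpha\le P_a$, all $\eta_\alpha$ and $\eta_{\alpha\beta}$ lie in $[0,n]$.
Also $|G_{\alpha\beta}|\le1$.
Take a fixed nonnegative $\chi\in C_c^\infty(Q)$ equal to $1$ on $Q_0$.
Lemma \ref{lem:id} and integration by parts give $|\int\chi\Sc_{P_a}da|\le C$.
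By \eqref{eq:sign},
\begin{equation}\label{eq:L1}
\int_{Q_0}(1+|R|_{P_a})\,da\le C.
\end{equation}

Let $y\in E$.
By positive spanning, the covector $-d\psi-3\sum df_\alpha$ at $y$ is a combination of the $df_\alpha$ with coefficients in $[0,\ell'-3]$.
Hence the affine subspace $\{a\mid d\psi+a_\alpha df_\alpha=0\text{ at }y\}$ meets $[3,\ell']^N$.
It follows that the fiber $x^{-1}(y)\cap Q_0$ contains an $(N-n)$-dimensional unit disc.
The normal Jacobian of $x$ is $\det(\sum df_\alpha\otimes df_\alpha)^{1/2}/\det P_a$.
By the coarea formula, the image under $x$ of the Lebesgue measure on $Q_0$ has a density $m$ with
\begin{equation}\label{eq:m}
m\ge c\det P\quad\text{on }E.
\end{equation}
Now combine \eqref{eq:comp}, \eqref{eq:L1}, and \eqref{eq:m}.
\end{proof}

\step{Step 3}
Finally we choose $\psi$, following the scheme of \cite{S}.

\begin{proof}[Proof of Theorem \ref{thm:est}]
Put $\mathcal I=\int_ED_h$, which is finite and positive.
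Apply Kantorovich duality \cite[5.10]{V} to the probability measures $\mathcal I^{-1}D_h\vol$ on $E$ and $da$ on $[0,1]^N$, with the cost $-a\cdot F(x)$.
We get a coupling $\varpi$ and a continuous function $W$ such that the maximum in
\[\psi^0(x)=\max_{a\in[0,1]^N}\bigl(a\cdot F(x)-W(a)\bigr)\]
is attained at $a$ whenever $(x,a)$ lies in the support of $\varpi$.
This formula defines a convex $\Lambda^2$-Lipschitz function on the whole domain of $F$.

We claim that
\begin{equation}\label{eq:MA}
\mathcal I^{-1}D_h\le C\det\Hess\psi^0\quad\text{a.e.\ on }E.
\end{equation}
By Alexandrov's theorem and the $C^2$ Lusin property of convex functions \cite{Alb}, almost all of $E$ is covered by countably many compact sets, on each of which $\psi^0$ has the same second-order Taylor expansions as some $C^2$ function $\tilde\psi$.
Let $A$ be a compact subset of one of them.
If $x\in A$ and $(x,a)$ is in the support of $\varpi$, then $\psi^0-a\cdot F$ has a minimum at $x$.
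So at $x$,
\[d\tilde\psi=a_\alpha df_\alpha,\qquad0\le\Hess\tilde\psi-a_\alpha H_\alpha\le\Hess\psi^0.\]
The first equation defines an $N$-dimensional $C^1$ manifold of pairs $(x,a)$.
Its fibers over $x$ are affine subspaces, and meet the unit cube in sets of bounded $(N-n)$-volume.
By the area and coarea formulas for its two projections, the set of all $a$ occurring above has measure at most $C\int_A\det\Hess\psi^0$.
Since $\varpi$ is a coupling, this measure is at least $\mathcal I^{-1}\int_AD_h$.
This proves \eqref{eq:MA}.

Let $\psi^0_\delta$ be the Greene--Wu convolution, and put $\psi=\psi^0_\delta+2h$ and $P=\Hess\psi+H$.
For small $\delta$, the function $\psi$ is $C$-Lipschitz and $\Hess\psi\ge\Hess h$.
By \eqref{eq:MA},
\begin{equation}\label{eq:MA2}
\lim_{\delta\to0}\det\Hess\psi\ge c\,\mathcal I^{-1}D_h\quad\text{a.e.\ on }E.
\end{equation}
The definition of $D_h$ gives
\[D_h^{2/n}(\det P)^{1-2/n}\le(1+|R|_P)\det P.\]
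Integrate over $E$ and let $\delta\to0$.
Proposition \ref{prop:lin}, \eqref{eq:MA2}, and Fatou's lemma yield $\mathcal I^{2/n}\le C$.

Statement (1) follows by restricting the frame to the balls $\bar B(x,\rho/2)$, $x\in\bar B(o,\rho/2)$, and covering $\bar B(o,\rho/2)$ by boundedly many of the corresponding sets $E$.
Statement (2) follows from \eqref{eq:MA2} and $\mathcal I\le C$, by taking $\delta$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdd} and Corollary \ref{cor:had}]
By Lemma \ref{lem:frame} and Theorem \ref{thm:est} with $h=f_1$, the integral of $|L_j|$ over every ball of a definite radius is at most $C(n,r,V)$.
By G\"unther's comparison, $M$ is covered by $C(n,r,V)$ such balls.
This proves the global estimate.

Under the bound $K\le1$, the ratio of $\vol B(y,s)$ to the volume of the spherical $s$-ball is nondecreasing for $s\le r$.
So for $s\le r/2$, the rescaled manifold $s^{-1}M$ has $K\le1$, injectivity radius $\ge2$, and balls of radius $2$ of volume at most $C(n,r,V)$.
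The same covering argument bounds the integral of $|L_j|$ over its unit balls, which is the second estimate.

In the situation of Corollary \ref{cor:had}, the ratio $s^{-n}\vol B(y,s)$ is nondecreasing and its limit does not depend on $y$.
Hence it is at most $\theta$ for all $y$ and $s$, and the argument applies at every scale.
Both integrals in the corollary are scale invariant, so it remains to check $\kappa^{n/2}\le C(n)D_h$.
If $P$ has eigenvalues $\lambda_l$, then by the inequality of arithmetic and geometric means,
\[|R|_P\ge c\kappa\sum_{l<m}(\lambda_l\lambda_m)^{-1}\ge c\kappa(\det P)^{-2/n}.\qedhere\]
\end{proof}

\section{Convergence}\label{sec:conv}

We work in the following local setting.
The manifolds $(M_i,o_i)$ converge to $(X,o)$, and $F_i$ are convex frames of size $\Lambda$ on $\bar B(o_i,\rho)$ converging uniformly to a map $F$.
Either all $M_i$ have $K\le1$ and injectivity radius $\ge r\ge10\rho$, or all have $K\ge-1$.
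We often omit the index $i$.
Put
\[U=\{x\in B(o,\rho)\mid|F(x)|<\rho/16\Lambda\}.\]

\begin{dfn}\label{dfn:test}
A \textit{test function} is a uniformly convergent and uniformly Lipschitz sequence of smooth functions $u_i$ on $\bar B(o_i,\rho)$ such that $\pm\Hess u_i\le\Hess h_i$ for some uniformly Lipschitz smooth functions $h_i$.
A \textit{cutoff} is a sequence $\zeta\circ F_i$, where $\zeta$ is smooth and compactly supported in the open $\rho/16\Lambda$-ball around $0\in\R^N$.
A test function is \textit{localized} if it is the product of a cutoff and a test function.
\end{dfn}

The components of the frame are test functions, and so is any smooth function of finitely many test functions.
Finitely many test functions admit common functions $h_i$ with $\Hess h_i\ge g$.
By \eqref{eq:bilip}, cutoffs are supported in the interior of $E_i$, and their limits are dense in $C_0(U)$.
By a \textit{family} we now mean a finite list of test functions that begins with the frame.

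We prove the following by reverse induction on $k$.

\begin{thm}\label{thm:ind}
Let $\Omega$ be a product of $k$ factors, each of which is $g$ or $(v|w)$ for some test functions $v$ and $w$.
Then for every cutoff $\varphi$, test function $u$, and $t>0$, the numbers $T_t(\varphi\Omega;u)$ converge as $i\to\infty$.
\end{thm}

We first record some uniform estimates.
Fix a family and $\Omega$, take $h_i$ common to all the functions involved, and put $D_i=D_{h_i}$.
By Theorem \ref{thm:est}, the integrals of $D_i$ over $\bar B(o_i,\rho/2)$ are bounded.
By \eqref{eq:dom}, every derivative $\partial^{\,\iota}$ in $(a,t)$ satisfies
\begin{equation}\label{eq:u1}
|\partial^{\,\iota}\tau_t(\Omega;u_a)|\le C(1+|a|)^CD_i,
\end{equation}
uniformly in $i$ and locally uniformly in $t>0$.
Moreover, there is a continuous norm $\|\cdot\|$ on the Schwartz space such that, pointwise on $\bar B(o_i,\rho)$ and for $0<t\le1$,
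\begin{equation}\label{eq:u2}
\left|\int\chi\,\tau_0(\Omega)\,da\right|\le\|\chi\|D_i,\qquad\left|\int\chi\,\bigl(\tau_t(\Omega)-\tau_0(\Omega)\bigr)\,da\right|\le\sqrt t\,\|\chi\|D_i.
\end{equation}
Indeed, $[\Omega\,e^{\Hess u_a+tR}]$ is a polynomial in $(a,t)$ with coefficients bounded by $CD_i$.
The linear surjection $a\mapsto\nabla u_a(x)$ has singular values bounded above and below.
So it pushes the product of $\chi$ and a monomial forward to a function with controlled supremum and Lipschitz constant.
The integrals of such a function against $\gamma_t$ and $\gamma_0$ differ by $O(\sqrt t)$.

The proof has three steps.
Step 1 treats $t=0$, Step 2 identifies the metric in the limit, and Step 3 carries out the induction.

\step{Step 1}
The following will be the initial condition for the heat equation.

\begin{prop}\label{prop:zero}
Let $\varphi,p_1,\dots,p_k,q_1,\dots,q_k$ be test functions, at least one of which is localized.
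Then for any family, $T_0(\varphi(p|q))$ converges as a tempered distribution in $a$.
\end{prop}

\begin{proof}
By \eqref{eq:u2}, it suffices to test against $\chi\in C_c^\infty$.
We are free to enlarge the family.
Indeed, if $a'$ denotes the added coefficients, the argument for \eqref{eq:u2} shows that $\int\chi(a)T_0(\varphi(p|q))\,da$ is locally Lipschitz in $a'$, uniformly in $i$.
So its convergence as a distribution in $a'$ implies its convergence at $a'=0$.
We use induction on $k$.

Let $k=0$, and add $\varphi$ to the family.
Let $a$ range over a bounded open set $O$.
Choose constants $s_0$ and $\lambda$, independent of $i$, such that $\tilde u_a=u_a+\lambda b$ is less than $s_0-1$ on $E_i$ and greater than $s_0+1$ outside $B(o_i,3\rho/8)$.
For almost all $a$ this is a Morse function.
Let $\nu_i(a)$ be the number of its critical points in $\bar B(o_i,\rho/2)$.
Since $b$ is a test function, the area formula, \eqref{eq:dom}, and Theorem \ref{thm:est} give
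\begin{equation}\label{eq:count}
\int_O\nu_i\,da\le C\int_{\bar B(o_i,\rho/2)}\sup_{a\in O}|\det\Hess\tilde u_a|\le C.
\end{equation}
Put
\[W_i(a)=\sum_{d\tilde u_a(x)=0}(-1)^{\ind x}\min\{\tilde u_a(x)-s_0,0\}.\]
On the manifold of critical pairs $(x,a)$, the differential of $\tilde u_a(x)$ is $f_\alpha(x)\,da_\alpha$.
As in the proof of Lemma \ref{lem:gauss}, Stokes' theorem gives $\partial_\varphi W_i=T_0(\varphi)$ on $O$; here we use that $\varphi$ is supported in $E_i$, where $b$ vanishes.
Thus it suffices to show that $W_i$ is a Cauchy sequence in $L^1(O)$.

Consider the persistence module given by the real homology of $\{\tilde u_a\le s\}$ for $s<s_0$, and by $0$ for $s\ge s_0$.
By Morse theory its barcode has at most $\nu_i(a)$ bars, and $-W_i(a)$ is the sum of their lengths, with sign $(-1)^d$ for a bar in degree $d$.
The uniform local contractibility from Section \ref{sec:frame} allows us to construct maps and homotopies skeleton by skeleton, as in \cite{Peter}.
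For large $i$ and $i'$ we obtain continuous maps $B(o_i,7\rho/16)\to M_{i'}$ and $B(o_{i'},7\rho/16)\to M_i$ that move points by $o(1)$.
On the balls of radius $3\rho/8$, their compositions are homotopic to the inclusions, by homotopies whose tracks have diameter $o(1)$.
The functions $\tilde u_a$ are uniformly Lipschitz and converge uniformly.
So these maps give an $\varepsilon$-interleaving of the two modules, where $\varepsilon\to0$ as $i,i'\to\infty$, uniformly in $a\in O$.

By the algebraic stability theorem (see \cite{BL}), there is a partial matching of the bars in each degree such that matched endpoints differ by at most $\varepsilon$ and unmatched bars have length at most $2\varepsilon$.
Hence
\[|W_i-W_{i'}|\le2\varepsilon(\nu_i+\nu_{i'}).\]
Together with \eqref{eq:count}, this proves the case $k=0$.

Let $k\ge1$.
First, $T_0((p|q))$ converges if one of the entries is localized.
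Indeed, by symmetry we may assume it is $p_1$, and then we apply \eqref{eq:closed} with $\varphi=p_1$ and the inductive assumption.
Now consider
\[A(y_0,\dots,y_{2k})=T_0\bigl(y_0(y_1,\dots,y_k|y_{k+1},\dots,y_{2k})\bigr),\]
where one of the test functions $y_l$ is localized.
If we add to $A$ the expression with $y_0$ and $y_l$ interchanged, the Leibniz rule gives an expression of the kind just treated, with the entry $y_0y_l$.
Thus $A$ is alternating in all its arguments, modulo convergent sequences.
But its complete antisymmetrization vanishes, since by \eqref{eq:minor} the integrand is a sum of products of symmetric pairings.
Therefore $A$ converges.
\end{proof}

\step{Step 2}
Let $G_i$ be the matrix field \eqref{eq:G} of the frame $F_i$.
Near a singular point of $X$, it need not converge.
We show that it converges in all the directions that matter.

Fix a countable dense set $\mathcal Y\subset U$.
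Call a Lipschitz curve $\sigma\colon(-\varepsilon,\varepsilon)\to U$ \textit{regular} if $F\circ\sigma$ and all the functions $|y\sigma|^2$, $y\in\mathcal Y$, are differentiable at $0$.
We call $(F\circ\sigma)'(0)\in\R^N$ a \textit{regular velocity} at $\sigma(0)$.

\begin{clm}\label{clm:vel}
Let $v$ and $\bar v$ be regular velocities at $x\in U$, and let $x_i\to x$.
Then $G_i(x_i)(v,\bar v)$ converges, and the limit does not depend on the choice of $x_i$.
\end{clm}

\begin{proof}
Let $\sigma$ and $\bar\sigma$ be the corresponding curves.
Let $v_i\in T_{x_i}M_i$ be the vector such that $dF_i(v_i)$ is the orthogonal projection of $v$ to the image of $dF_i$.
Define $\bar v_i$ in the same way.
These vectors are bounded, and $G_i(x_i)(v,\bar v)=\langle v_i,\bar v_i\rangle$.
In this proof, $o(1)$ denotes a quantity whose absolute value tends to $0$ if we first take $\limsup_{i\to\infty}$ and then let $s\to0^+$.

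Take points $z^\pm$ within $s^2$ of $\sigma(\pm s)$, lift them to $z_i^\pm\to z^\pm$, and put $w_i^\pm=s^{-1}\log_{x_i}z_i^\pm$.
By convexity, $df_\alpha(w_i^\pm)\le\pm v_\alpha+o(1)$ for all $\alpha$.
Adding the two inequalities and using positive spanning, we get $w_i^++w_i^-=o(1)$.
Hence $dF_i(w_i^\pm)=\pm v+o(1)$, and so
\begin{equation}\label{eq:vel}
w_i^\pm=\pm v_i+o(1).
\end{equation}

Let $y\in\mathcal Y$ and $y_i\to y$.
By Hessian comparison, the quantity
\[|y_iz_i^\pm|^2-|y_ix_i|^2+2s\langle\log_{x_i}y_i,w_i^\pm\rangle\]
is nonnegative if $K\le1$, and is at most $C|x_iz_i^\pm|^2$ if $K\ge-1$.
Divide by $s$ and use \eqref{eq:vel} for both signs.
In either case we obtain
\[\lim_{i\to\infty}\langle\log_{x_i}y_i,v_i\rangle=-\tfrac12(|y\sigma|^2)'(0).\]
Now choose $y=y(s)\in\mathcal Y$ within $s^2$ of $\bar\sigma(s)$.
By \eqref{eq:vel} for $\bar\sigma$,
\[\langle v_i,\bar v_i\rangle=-\tfrac1{2s}(|y\sigma|^2)'(0)+o(1).\]
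The first term on the right involves only $X$, and the claim follows.
\end{proof}

Choose Borel maps $\iota_i\colon U\to M_i$ with $\iota_i(x)\to x$.
Let $G^X(x)$ be the lexicographically least cluster point of the bounded sequence of matrices $G_i(\iota_i(x))$.
Then $G^X$ is Borel, $0\le G^X\le I$, and the limit in Claim \ref{clm:vel} equals $G^X(x)(v,\bar v)$.

\begin{prop}\label{prop:trace}
Let $\Omega$, $u$, and $t$ be as in Theorem \ref{thm:ind}.
Suppose that along a subsequence the measures $\tau_t(g\Omega;u)\vol$ and $\tau_t((f_\alpha|f_\beta)\Omega;u)\vol$, $1\le\alpha,\beta\le N$, converge weakly on $U$ to $\mu^g$ and $\mu_{\alpha\beta}$.
Then
\[\mu^g=G^X_{\alpha\beta}\,\mu_{\alpha\beta}.\]
\end{prop}

\begin{proof}
Choose $h_i$ with $\Hess h_i\ge g$ and $\Hess h_i\ge\pm\Hess u_i$.
Take $\psi_i$ and $S_i$ from Theorem \ref{thm:est}(2) with $\varepsilon=1/i$.
Apply the construction in the proof of Proposition \ref{prop:lin} to $\psi_i$.
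It gives a cube $Q_0$ independent of $i$, uniformly Lipschitz maps $x_i\colon Q_0\to M_i$, Hessians $P_{i,a}$, and densities $m_i$.
We may assume that $x_i$ converges uniformly to a Lipschitz map $x_\infty\colon Q_0\to X$.

For a bilinear form $\omega$, let $w_i(\omega)(a)$ be the value of $\tau_t(\omega\Omega;u)/m_i$ at $x_i(a)$ if $x_i(a)\in E_i\setminus S_i$, and $0$ otherwise.
Let $\omega$ be $g$ or $(f_\alpha|f_\beta)$.
By \eqref{eq:dom}, \eqref{eq:m}, and the choice of $\psi_i$ and $S_i$, the functions $w_i(\omega)$ are uniformly bounded, and for each cutoff $\varphi$,
\[T_t(\varphi\omega\Omega;u)=\int_{Q_0}\varphi(x_i(a))\,w_i(\omega)\,da+o(1).\]
After passing to a subsequence, $w_i(\omega)$ has a weak-$*$ limit $w(\omega)$ in $L^\infty(Q_0)$.
The corresponding limit measure on $U$ is the image of $w(\omega)\,da$ under $x_\infty$.
So it suffices to show that $w_i(\omega_i)\to0$ in measure on $x_\infty^{-1}(U)$, where $\omega_i$ is the form at $x_i(a)$ given by
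\[\omega_i=g-G^X_{\alpha\beta}(x_\infty(a))\,(f_\alpha|f_\beta).\]
By \eqref{eq:mixed}, \eqref{eq:comp}, and \eqref{eq:m},
\[|w_i(\omega_i)|\le C(1+|R|_{P_{i,a}})^{n/2}|\omega_i|_{P_{i,a}}.\]
By \eqref{eq:L1}, $|R|_{P_{i,a}}$ is bounded in $L^1(Q_0)$.
It remains to prove that $|\omega_i|_{P_{i,a}}\to0$ almost everywhere on $x_\infty^{-1}(U)$, along a subsequence.

Consider the nonnegative, uniformly bounded matrices
\[J_i(a)=\bigl(P_{i,a}^{-1}(df_\alpha,df_\beta)\bigr)_{\alpha,\beta}=-d_a(F_i\circ x_i).\]
They converge weakly-$*$ to $J=-d(F\circ x_\infty)$.
Let $\Pi(a)$ be the orthogonal projection onto the kernel of $J(a)$.
The nonnegative functions $\tr(\Pi J_i)$ have integrals tending to $0$.
Hence, along a subsequence, $J_i\Pi\to0$ almost everywhere.

By Rademacher's theorem, for almost every $a\in x_\infty^{-1}(U)$ all the curves $s\mapsto x_\infty(a+s\xi)$ are regular.
So the image of $J(a)$ consists of regular velocities at $x_\infty(a)$.
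By Claim \ref{clm:vel}, the bounded matrices $A_i=G_i(x_i(a))-G^X(x_\infty(a))$ satisfy $(I-\Pi)A_i(I-\Pi)\to0$.
Since $\omega_i=(A_i)_{\alpha\beta}(f_\alpha|f_\beta)$, we conclude that
\[|\omega_i|_{P_{i,a}}^2=\tr(A_iJ_iA_iJ_i)\to0.\qedhere\]
\end{proof}

\step{Step 3}
We now derive the heat equation.

\begin{proof}[Proof of Theorem \ref{thm:ind}]
For $k>n$ we have $\Omega=0$.
Assume the theorem for $k+1$ factors.
By \eqref{eq:u1}, the derivatives of those expressions in the directions of test functions converge as well.

Fix a family containing $u$ and the functions appearing in $\Omega$.
Greek indices now run over this family, and $G^X$ is extended by zero.
Let $\mathcal F$ be the finite set of products of $k$ factors of the form $g$ or $(f_\alpha|f_\beta)$.
By \eqref{eq:u1}, every subsequence has a further subsequence along which the measures $D_i\vol$ and $\tau_t(\Omega';u_a)\vol$ converge weakly on $U$, for all $\Omega'\in\mathcal F$, all $a$, and all $t>0$.
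Take two such subsequences.
We must show that the limits of the latter measures agree.

Let $\mu$ be the sum of the two limits of $D_i\vol$.
The difference of the two limits of $\tau_t(\Omega';u_a)\vol$ has a density $\Delta_x(\Omega')(a,t)$ with respect to $d\mu(x)$.
We may assume that, for $\mu$-almost every $x$, it is smooth in $(a,t)$ and that each derivative has polynomial growth in $a$, locally uniformly in $t>0$.
To see this, choose densities for these measures and for all their derivatives at rational $(a,t)$.
The Taylor estimates given by \eqref{eq:u1} hold for them almost everywhere, so they extend by continuity.

Let $p$ and $q$ be $k$-tuples from the family, and let $\varphi$ be any cutoff.
Apply Lemma \ref{lem:swap} with a cutoff $\varphi'$.
First take $v=f_\alpha$ and $w=f_\beta$.
The terms of $\mathcal E$ have $k+1$ factors, so they converge along the whole sequence and cancel in the difference.
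Since $\varphi$ is arbitrary,
\begin{equation}\label{eq:h1}
\partial_\alpha\partial_\beta\Delta_x((p|q))=\sum_{l,m}(-1)^{l+m}\partial_{p_l}\partial_{q_m}\Delta_x\bigl((f_\alpha|f_\beta)(p^l|q^m)\bigr).
\end{equation}
Next, on each $M_i$ let $v=w$ run over the components of an isometric embedding, sum, and use \eqref{eq:nash}.
On the right side of \eqref{eq:swap}, the factor $(v|w)$ is replaced by $g$ and the embedding disappears.
Again $\mathcal E$ converges by the inductive assumption.
Therefore
\begin{equation}\label{eq:h2}
2\partial_t\Delta_x((p|q))=\sum_{l,m}(-1)^{l+m}\partial_{p_l}\partial_{q_m}\Delta_x\bigl(g\,(p^l|q^m)\bigr).
\end{equation}
For $k=0$ both sums are empty.
Combining \eqref{eq:h1} and \eqref{eq:h2} with Proposition \ref{prop:trace}, we find that for $\mu$-almost every $x$,
\begin{equation}\label{eq:heat}
\partial_t\Delta_x((p|q))=\tfrac12G^X_{\alpha\beta}(x)\,\partial_\alpha\partial_\beta\Delta_x((p|q)).
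\end{equation}
This holds first for rational $(a,t)$, and then for all $(a,t)$ by continuity.

By Proposition \ref{prop:zero}, the two subsequences give the same limit at $t=0$.
So by \eqref{eq:u2}, for the limit $\varphi$ of any cutoff, any Schwartz function $\chi$, and $t\le1$,
\[\left|\int_U\varphi(x)\int\chi\,\Delta_x((p|q))\,da\,d\mu(x)\right|\le\sqrt t\,\|\chi\|\int_U|\varphi|\,d\mu.\]
By separability, for $\mu$-almost every $x$ we have $|\int\chi\,\Delta_x((p|q))\,da|\le\sqrt t\,\|\chi\|$ for all $\chi$ and all $t\le1$.

For fixed $x$, equation \eqref{eq:heat} has constant coefficients.
Thus the Fourier transform of $\Delta_x((p|q))$ in $a$, multiplied by $e^{tG^X(x)(\xi,\xi)/2}$, is a distribution independent of $t$.
By the last estimate it tends to $0$ as $t\to0$.
Hence $\Delta_x((p|q))=0$.
Applying Proposition \ref{prop:trace} once for each factor $g$, we obtain $\Delta_x(\Omega')=0$ for all $\Omega'\in\mathcal F$.
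\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
By Lemma \ref{lem:frame}, the setting of this section is available at every $o\in X$.
Theorem \ref{thm:est} bounds the total variation of $\Phi_{n-2j}(M_i)$ near $o$.
Theorem \ref{thm:ind} and \eqref{eq:LK} give weak convergence on a neighborhood of $o$, and hence on $X$ by a partition of unity.

After decreasing $r$, the whole argument takes place in an arbitrarily small ball around $o$.
Suppose two limit spaces contain isometric open subsets.
Then we can apply the argument to the sequence that alternates between the two approximations of a small ball in these subsets.
This shows that the limit measures agree there.
If the subset is a smooth Riemannian manifold, it has $K\le1$, and one of the two approximations may be taken to be constant.
\end{proof}

\begin{rem}\label{rem:tensor}
For $k=n-2$ and $u=0$, Theorem \ref{thm:ind} says that the measures $[(p|q)R]\vol$ converge.
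These are the components of the dual curvature tensor of \cite{LP}.
So the theorem includes the convergence conjectured in \cite[1.5]{F}, with test functions understood as in Definition \ref{dfn:test}.
For $k=n-2j$ it gives the same statement for the tensor $R^j$.
\end{rem}

\section{Appendix}\label{sec:app}

It remains to construct frames under a lower curvature bound.
We use two facts from \cite[\S5.1]{Pet:sc}: a noncollapsed limit of unit speed geodesics, not necessarily minimizing, is a quasigeodesic, and a quasigeodesic has a unit right tangent vector.

\begin{proof}[Proof of Theorem \ref{thm:cbb}]
Let $o\in X$ and $o_i\to o$.
The space of directions $\Sigma_o$ is compact and has radius $>\pi/2$, and the directions of unique minimizing geodesics are dense in it.
By the first variation formula, there are $c>0$ and a finite set $\mathcal P\subset X\setminus\{o\}$ such that, for every $\xi\in\Sigma_o$, some distance function $|p\cdot|$, $p\in\mathcal P$, has derivative at least $3c$ in the direction $\xi$.
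Lift each $p$ to $p_i\to p$.

We claim that the following holds for some $\rho_0>0$ and all large $i$.
For every unit vector $v$ at a point $x\in\bar B(o_i,\rho_0)$, there is $p\in\mathcal P$ such that $\langle v,w\rangle>2c$ for all initial directions $w$ of minimizing geodesics from $x$ to $p_i$.
Otherwise, along a subsequence there are points $x_i\to o$ and unit vectors $v_i$ at $x_i$ for which this fails.
By semiconcavity, the geodesics $\sigma_i(s)=\exp_{x_i}(-sv_i)$ satisfy
\[|p_i\sigma_i(s)|\le|p_ix_i|+2cs+Cs^2\]
for all $p\in\mathcal P$ and small $s\ge0$.
A partial limit is a quasigeodesic starting at $o$.
Its right tangent vector contradicts the choice of $\mathcal P$, which proves the claim.

We may assume that $\mathcal P$ is disjoint from $\bar B(o,2\rho_0)$.
Let $w_p$ be a Greene--Wu convolution of $-|p_i\cdot|$, normalized to vanish at $o_i$.
As the width of the convolution tends to $0$, the limits of its gradients along any sequence of points converging to $x$ lie in the convex hull of the minimizing directions from $x$ to $p_i$.
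By the claim and compactness, \eqref{eq:pre} holds on $B(o_i,\rho_0)$ if the width is small enough depending on $i$, and the constants are independent of $i$.
Let the widths tend to $0$ as $i\to\infty$.
The formula in the proof of Lemma \ref{lem:frame} then gives uniformly convergent convex frames of a fixed size.

Now Theorems \ref{thm:est} and \ref{thm:ind} apply near every point of the compact space $X$.
Independence of the approximating sequence follows by alternating two sequences.
\end{proof}

\begin{rem}\label{rem:cbb}
The radius assumption cannot be removed from this construction.
On a two-dimensional cone of total angle less than $\pi$, a semiconvex function has nonnegative derivative in every direction at the vertex.
So all convex functions are nondecreasing along the rays from the vertex, and their differentials cannot positively span.
Under an upper curvature bound this obstruction is absent, because minimizing geodesics can be extended.
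That is why Theorem \ref{thm:conv} needs no assumption on the limit.
\end{rem}

\end{document}
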